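\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Teo}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\numberwithin{equation}{section}

\title{Non-flat tori with Euclidean stable norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stable norm, asymptotic cone, periodic metric, bounded distance, uniform graph}
\subjclass[2020]{53C23, 53C22, 37J51, 51F30}

\begin{document}

\begin{abstract}
We study whether a periodic Riemannian metric on $\R^n$ whose asymptotic cone is Euclidean has to be flat, as it does in the plane.
We show that the answer is negative in every finite class of smoothness: for $n\ge5$ the torus $\T^n$ carries non-flat metrics of class $C^{n-4}$ with Euclidean stable norm.
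More generally, every Euclidean norm on the first homology of a closed $n$-manifold is the stable norm of such a metric.
By a variant of the construction, every Euclidean space is at bounded distance from a graph with bounded degrees and pinched edge lengths.
This answers a question of Burago and Ivanov, who had settled the case of the plane.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A periodic metric on $\R^n$, or on a nilpotent Lie group, looks homogeneous when it is observed from far away.
Its asymptotic cone is determined by a single norm on the abelianization, the \emph{stable norm} \cite{Pan83,Bre14}.
In several cases the cone approximates the metric very well.
Burago proved that a $\Z^n$-invariant length metric on $\R^n$ is at bounded distance from its stable norm \cite{Bur92}.
Le Donne, Nicolussi Golo and Sambusetti proved that a left-invariant Riemannian metric on the Heisenberg group is at bounded distance from its cone, and that two such metrics are asymptotic exactly when they induce the same scalar product on the abelianization \cite{LNS}.
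Their results were extended to all groups of step two in \cite{LNNR}.

These theorems go from the metric to its cone.
The present paper is concerned with the opposite direction.
The stable norm of a left-invariant Riemannian metric is Euclidean, and one would like to know to what extent this property singles out homogeneous metrics among periodic ones.
The basic case is the following rigidity problem.

\smallskip
\emph{Is a Riemannian torus with Euclidean stable norm necessarily flat?}
\smallskip

In dimension two the answer is positive.
Bangert showed that differentiability of the stable norm at a rational direction forces the torus to be foliated by shortest closed geodesics, and deduced flatness from Hopf's theorem \cite{Ban94,Hop48}; see also \cite{Mat90,MS11}.
In higher dimension, Burago and Ivanov obtained flatness from the absence of conjugate points \cite{BI94}, and from minimality of the asymptotic volume \cite{BI95}.
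Much less is known about the stable norm alone.
Its differentiability was investigated by Burago, Ivanov and Kleiner \cite{BIK97}.
The metrics of Hedlund type, which are small on a few thin tubes and large elsewhere, realize all symmetric polytopes with rational vertex directions as unit balls \cite{Hed32,Ban90,BB06,Jot09}.
To our knowledge, the problem above was open for every $n\ge3$ and in every class of smoothness.

We will see that a metric of Hedlund type can have a perfectly round stable norm, provided that the tubes contain a suitable solenoid.

\subsection{Detailed results}
Let $M$ be a closed connected manifold and $g$ a continuous Riemannian metric on $M$.
The stable norm of $g$ is the norm on $H_1(M;\R)$ whose unit ball is the closed convex hull of the classes $[\gamma]/\ell_g(\gamma)$, where $\gamma$ runs over non-constant closed Lipschitz curves.
Our main result is the following.

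\begin{Teo}\label{TEO1}
Let $M$ be a closed connected manifold of dimension $n\ge5$, and let $|\cdot|$ be a Euclidean norm on $H_1(M;\R)$.
Then there is a Riemannian metric $g_0$ of class $C^{n-4}$ on $M$ whose stable norm is $|\cdot|$.

Moreover, there is a compact set $\Lambda\subset M$ of measure zero such that $|\cdot|$ is the stable norm of every continuous metric $g\ge g_0$ that agrees with $g_0$ at the points of $\Lambda$.
\end{Teo}

The second statement allows us to change the local geometry at will away from $\Lambda$.
In particular, the rigidity problem has a negative answer for metrics of class $C^k$, for every finite $k$, as soon as $n\ge k+4$.

\begin{Cor}\label{TEO2}
Let $n\ge5$.
\begin{enumerate}[label=(\alph*)]
\item For every flat metric on $\T^n$ there is a metric of class $C^{n-4}$ that has the same stable norm, has conjugate points, and has arbitrarily large volume.
On $\R^n$, the distances of the two lifted metrics have bounded difference.
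\item Let $G$ be a simply connected nilpotent Lie group of dimension $n$ with a lattice $\Gamma$.
Every left-invariant Riemannian metric on $G$ is asymptotic to a $\Gamma$-invariant metric of class $C^{n-4}$ that has constant positive curvature on an open set.
\end{enumerate}
\end{Cor}

The theorem does not cover metrics of class $C^\infty$, nor the dimensions $3$ and $4$.
These cases remain open.

Next, we consider discrete approximations.
Following \cite{BI15}, a connected metric graph is \emph{uniform} if its degrees are bounded and its edge lengths lie between two positive constants.
A periodic graph has a polyhedral stable norm, so it is never at bounded distance from a Euclidean space of dimension at least two.
Burago and Ivanov found a non-periodic uniform graph at bounded distance from the Euclidean plane, and asked about higher dimensions \cite{BI15}.

\begin{Teo}\label{TEO3}
For every $n$ there are a uniform graph, with vertex set $\mathcal V$ and distance $d$, a map $p:\mathcal V\to\R^n$ and a constant $C$, such that $p(\mathcal V)$ is $C$-dense and
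\[
\bigl|\,d(x,x')-|p(x)-p(x')|\,\bigr|\le C,\qquad\forall x,x'\in\mathcal V.
\]
\end{Teo}

Theorem~\ref{TEO1} starts from the identity
\begin{equation}\label{eq:kink}
\int_0^1(y-c)_+\,\dd c=\frac{y^2}2,\qquad y\in[0,1].
\end{equation}
Imagine a traveler who is offered at each step a finite choice of displacements, at prices that depend on a parameter $c$.
For fixed $c$ the best gain is a piecewise linear function of the momentum.
If $c$ runs through an equidistributed sequence, then by \eqref{eq:kink} the average gain can be exactly quadratic.
The use of equidistributed weights for this purpose comes from \cite{BI15}, where the weights depend on the height in the plane.

Here the sequence is read from a \emph{clock} that the traveler carries along, namely a point of a solenoid.
A solenoid is compact, so the clock fits inside $M$.
The choices are realized by a horseshoe.
The main difficulty is that a curve in $M$ may leave the solenoid and come back at a more convenient time of the clock.
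We prevent this by embedding the solenoid so sparsely that resetting the clock costs more than it yields.
The nested tubes that we use are in the spirit of \cite{BF76,FY81}.
Paying for smoothness with dimension goes back to Whitney \cite{Whi35}, and also occurs in the examples of \cite{BIK97}.
For Theorem~\ref{TEO3} there is no room for a clock, and we let each coordinate of $\R^n$ serve as its own.

Section~\ref{sec:prel} contains a criterion for computing stable norms and an estimate on equidistribution.
The discrete model is described in Section~\ref{sec:model} and the clock in Section~\ref{sec:clock}.
They are combined in Section~\ref{sec:metric}, which ends with the proofs of Theorem~\ref{TEO1} and Corollary~\ref{TEO2}.
Theorem~\ref{TEO3} is proved in Section~\ref{sec:graph}.
Two elementary topological constructions are postponed to Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

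\subsection{Definitions}
We write $H_\Z\subset H_1(M;\R)$ for the lattice of integral classes, and we assume that $H_1(M;\R)\neq0$, since otherwise there is nothing to prove.
A norm on $H_1(M;\R)$ and its dual norm on $H^1(M;\R)$ are denoted by the same symbol.
The dual of the stable norm of $g$ is
\[
\|\xi\|_g=\sup_\gamma\frac{\pair{\xi}{[\gamma]}}{\ell_g(\gamma)} .
\]
A continuous $1$-form \emph{represents} $\xi$ if it equals $\alpha+\dd u$, where $\alpha$ is a smooth closed form in the class $\xi$ and $u$ is a function of class $C^1$.

For an integrable function $F$ on $[0,1]$ we set $\bar F:=\int_0^1F$.
We fix a smooth function $\rho\ge0$ on $\R/\Z$ with support in $(\frac13,\frac23)$ and integral $1$.

\subsection{Calibrations}

\begin{Lem}\label{lem:calib}
Let $g$ be a continuous Riemannian metric on $M$ and $\xi\in H^1(M;\R)$.
Suppose that $\xi$ is represented by a form $\Omega$ with $|\Omega|_g\le1$, and that there is a $C^1$ curve $\sigma:[0,\infty)\to M$ of infinite length with $\Omega(\sigma')=|\sigma'|_g$.
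Then $\|\xi\|_g=1$.
\end{Lem}
\begin{proof}
For every closed curve we have $\pair\xi{[\gamma]}=\int_\gamma\Omega\le\ell_g(\gamma)$.
On the other hand, close up an initial arc of $\sigma$ of length $\ell$ by a path of length at most $D:=\operatorname{diam}M$.
The resulting loop satisfies $\pair\xi{[\gamma]}\ge\ell-D$ and $\ell_g(\gamma)\le\ell+D$.
Let $\ell\to\infty$.
\end{proof}

\subsection{The folded van der Corput sequence}\label{sec:vdc}
Fix an integer $q\ge2$.
The digits $d_i(l)\in\{0,\dots,q-1\}$ of $l\in\Z$ are defined by $l\equiv\sum_{i=1}^jd_i(l)q^{i-1}\pmod{q^j}$ for all $j$.
For $j\ge0$ set
\[
x_j(l):=\sum_{i=1}^jd_i(l)q^{-i},\qquad c_j(l):=|2x_j(l)-1|,\qquad c(l):=\lim_{j\to\infty}c_j(l).
\]
The sequence $c_j$ has period $q^j$, takes values in $[0,1]$, and satisfies $|c_j-c_{j-1}|\le2q^{1-j}$.
The next lemma is a variant of classical estimates \cite{KN74}.
We need its decomposition by scales.

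\begin{Lem}\label{lem:vdc}
There is $C=C(q)$ with the following property.
Let $F:[0,1]\to\R$ be convex and $1$-Lipschitz.
Then there are $q^j$-periodic sequences $D_j:\Z\to\R$ of mean zero, for $j\ge1$, such that for all $l\in\Z$ and all finite intervals $I\subset\Z$
\begin{gather}
\Bigl|\sum_{i\in I}D_j(i)\Bigr|\le Cjq^{-j},\qquad j\ge1,\label{eq:vdc1}\\
\Bigl|F(c_j(l))-\bar F-\sum_{i=1}^jD_i(l)\Bigr|\le2q^{-j},\qquad j\ge0.\label{eq:vdc2}
\end{gather}
In particular, the sums $\sum_{l\in I}(F(c(l))-\bar F)$ are bounded by a constant that depends only on $q$.
\end{Lem}
\begin{proof}
The formula $f(x):=F(|2x-1|)$, $x\in[0,1]$, defines a $2$-Lipschitz function on $\R/\Z$ with integral $\bar F$.
Its derivative has integral zero and total variation at most $16$.
Hence, for almost every translate $E$ of a finite subgroup of $\R/\Z$,
\begin{equation}\label{eq:koksma}
\Bigl|\sum_{x\in E}f'(x)\Bigr|\le16 .
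\end{equation}
To see this, compare each value $f'(x)$ with the average of $f'$ between $x$ and the next point of $E$.

Set
\[
\Delta_j(l):=f(x_j(l))-f(x_{j-1}(l))=\int_0^{d_j(l)q^{-j}}f'(x_{j-1}(l)+s)\,\dd s .
\]
Consider a block of integers $[aq^i,(a+1)q^i)$ with $i\le j-1$.
On this block $d_j$ is constant, and $x_{j-1}$ runs through a translate of the subgroup of order $q^i$.
By \eqref{eq:koksma}, the sum of $\Delta_j$ over the block is at most $16q^{1-j}$ in absolute value.
An interval $[0,N)$ with $N\le q^j$ is a disjoint union of at most $qj$ such blocks.
So the sum of $\Delta_j$ over it is $O(jq^{-j})$.

Let $D_j$ be $\Delta_j$ minus its mean over a period.
This mean is $O(jq^{-2j})$, and \eqref{eq:vdc1} follows by periodicity.
The sum $\sum_{i\le j}D_i$ equals $f(x_j)$ minus its mean over a period.
The latter mean is a Riemann sum of $f$ with mesh $q^{-j}$, which gives \eqref{eq:vdc2}.
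For the last assertion, let $j\to\infty$ in \eqref{eq:vdc2} and sum \eqref{eq:vdc1} over $j$.
\end{proof}

\section{A discrete model for Euclidean norms}\label{sec:model}

In this section we choose the displacements and their prices.
A curve in a Riemannian manifold can be run backwards, and thereby turn the clock back.
For this reason we split the displacements into finitely many groups $S_\nu$, each of which points in roughly one direction.
Item~\ref{mod:b} below expresses that going backwards within a group does not pay.

\begin{Prop}\label{prop:model}
Let $|\cdot|$ be a Euclidean norm on $H_1(M;\R)$.
There are a constant $A$, a finite set $\cN$, finite sets $S_\nu\ni\nu$ for $\nu\in\cN$, and, for $\mu\in S_\nu$, classes $w(\mu)\in2H_\Z$ and affine functions $L_\mu:[0,1]\to[1,\infty)$, such that the functions
\[
H_{\nu,\xi}(c):=\max_{\mu\in S_\nu}\bigl(\pair\xi{w(\mu)}-L_\mu(c)\bigr)
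\]
have the following properties for every $\xi\in H^1(M;\R)$ with $|\xi|=1$.
\begin{enumerate}[label=(\alph*)]
\item\label{mod:a} For every $\nu$, the function $H_{\nu,\xi}$ is convex and $A$-Lipschitz, and $\bar H_{\nu,\xi}\le0$.
\item\label{mod:b} If $\pair\xi{w(\nu)}\ge0$, then for all $\mu\in S_\nu$ and $c\in[0,1]$
\[
\pair\xi{w(\mu)}-H_{\nu,\xi}(c)+\bar H_{\nu,\xi}\ge2-L_\mu(c).
\]
\item\label{mod:c} There is $\nu$ with $\pair\xi{w(\nu)}\ge0$ and $\bar H_{\nu,\xi}=0$.
\end{enumerate}
\end{Prop}
\begin{proof}
The quadratic forms $\xi\mapsto\pair\xi v^2$, with $v\in2H_\Z$, generate a convex cone that is dense in the cone of non-negative forms.
A convex set contains the interior of its closure.
Hence we can write
\[
|\xi|^2=\sum_{i=1}^Na_i\pair\xi{v_i}^2,\qquad a_i>0,\quad v_i\in2H_\Z .
\]
Set $A:=\sum_i(|v_i|+2/a_i)$ and $T:=4+4A$.
For $\mu\in\Z^N$ define
\[
w(\mu):=\sum_i\mu_iv_i,\qquad
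L_\mu(c):=\frac T2+\sum_i\frac1{Ta_i}\Bigl(\frac{\mu_i(\mu_i-1)}2+c\mu_i\Bigr).
\]
Each bracket is non-negative at $c=0$ and at $c=1$, so $L_\mu\ge T/2$ on $[0,1]$.
For a unit covector $\xi$ put
\[
z_i:=Ta_i\pair\xi{v_i},\qquad \nu(\xi):=(\lfloor z_1\rfloor,\dots,\lfloor z_N\rfloor).
\]
Let $\cN$ be the finite set of all the vectors $\nu(\xi)$, and let $S_\nu:=\nu+\{0,1\}^N$.

\ref{mod:a}
For $\mu\in S_\nu$ we have $|\mu_i|\le Ta_i|v_i|+2$, so $L_\mu$ is $A$-Lipschitz.
Thus $H_{\nu,\xi}$ is a maximum of affine $A$-Lipschitz functions.
The maximum can be taken separately in each coordinate of $\mu$, and this gives
\[
H_{\nu,\xi}(c)=-\frac T2+\sum_i\frac1{Ta_i}\Bigl(\nu_iz_i-\frac{\nu_i(\nu_i-1)}2-c\nu_i+(z_i-\nu_i-c)_+\Bigr).
\]
With $y_i:=z_i-\nu_i$, the integral over $[0,1]$ of the $i$-th bracket is
\[
\frac{z_i^2}2-\frac{y_i^2}2+\int_0^1(y_i-c)_+\,\dd c .
\]
This is at most $z_i^2/2$, with equality when $y_i\in[0,1]$, by \eqref{eq:kink}.
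Therefore
\begin{equation}\label{eq:mean}
\bar H_{\nu,\xi}\le-\frac T2+\sum_i\frac{z_i^2}{2Ta_i}=\frac T2(|\xi|^2-1)=0,
\end{equation}
with equality for $\nu=\nu(\xi)$.

\ref{mod:b}
We have $\pair\xi{w(\mu)}\ge\pair\xi{w(\nu)}-\sum_i|v_i|\ge-A$ and $|H_{\nu,\xi}-\bar H_{\nu,\xi}|\le A$.
So the left-hand side is at least $-2A=2-T/2\ge2-L_\mu(c)$.

\ref{mod:c}
Take $\nu=\nu(\xi)$.
Then equality holds in \eqref{eq:mean}, and
\[
\pair\xi{w(\nu)}\ge\sum_iz_i\pair\xi{v_i}-\sum_i|v_i|\ge T-A>0 .\qedhere
\]
\end{proof}

\section{The clock}\label{sec:clock}

Fix $k\ge1$ and set $m:=k+1$.
We work on $Y:=(\R/\Z)\times\R^m$, with coordinates $(t,y)$.
The aim of this section is the following statement.
The function $P$ will be the penalty for leaving the solenoid $\Sigma$, and it has to dominate every advantage that can be gained by doing so.

\begin{Prop}\label{prop:clock}
There exist
\begin{itemize}
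\item a bounded map $V:Y\to\R^m$ of class $C^k$,
\item a compact set $\Sigma\subset\{|y|<2\}$ of measure zero that contains an integral curve $\tau\mapsto(\tau,y_\infty(\tau))$, $\tau\in\R$, of the field $Z_0:=\partial_t+V$,
\item a bounded function $P:Y\to[0,\infty)$ of class $C^k$ that vanishes on $\Sigma$,
\item a function $\tilde c:Y\setminus\{t=0\}\to[0,1]$ of class $C^k$ that is constant along the integral curve on each interval $(l,l+1)$, $l\in\Z$,
\end{itemize}
and a constant $C$ with the following property.
For every convex $A$-Lipschitz function $F:[0,1]\to\R$ there is $\varphi\in C^1(Y)$ with $\|\varphi\|_{C^1}\le CA$ and
\begin{equation}\label{eq:clock}
\bigl|Z_0\varphi+\rho(t)\,(F(\tilde c)-\bar F)\bigr|\le CAP,\qquad|\nabla_y\varphi|^2\le CA^2P .
\end{equation}
\end{Prop}

\subsection{The solenoid}
By Lemma~\ref{lem:braid} there are $\lambda\in(0,\frac14]$, an integer
\begin{equation}\label{eq:q}
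q\ge\lambda^{-k-7/8},
\end{equation}
and a smooth $q$-periodic curve $\gamma:\R\to\R^m$ with $|\gamma|\le1$ and
\begin{equation}\label{eq:sep}
|\gamma(\tau+l)-\gamma(\tau)|\ge5\lambda,\qquad\forall\tau\in\R,\ \forall l\in\Z\setminus q\Z .
\end{equation}
In the rest of the section, constants may depend on $k,\lambda,q,\gamma,\rho$, but not on the index $j$.

Define
\[
y_j(\tau):=\sum_{i=1}^j\lambda^{i-1}\gamma(q^{1-i}\tau),\qquad y_\infty:=\lim_{j\to\infty}y_j .
\]
The curve $y_j$ has period $q^j$, and its derivatives of any given order are bounded independently of $j$.
Let $D\subset\R^m$ be the open ball of radius $2$, and consider the local diffeomorphisms
\[
\Psi_j:(\R/q^j\Z)\times D\to Y,\qquad\Psi_j(\tau,e):=(\tau,\,y_j(\tau)+\lambda^je),\qquad j\ge0 .
\]
They satisfy
\begin{equation}\label{eq:nest}
\Psi_{j+1}(\tau,e)=\Psi_j\bigl(\tau,\gamma(q^{-j}\tau)+\lambda e\bigr),\qquad|\gamma(q^{-j}\tau)+\lambda e|\le\tfrac32 .
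\end{equation}

We claim that each $\Psi_j$ is injective.
This is clear for $j=0$.
Suppose that it holds for $j$ and that $\Psi_{j+1}(\tau,e)=\Psi_{j+1}(\tau',e')$.
By \eqref{eq:nest}, $\tau\equiv\tau'\pmod{q^j}$ and $|\gamma(q^{-j}\tau)-\gamma(q^{-j}\tau')|<4\lambda$.
Then \eqref{eq:sep} gives $\tau\equiv\tau'\pmod{q^{j+1}}$, and so $e=e'$.

Let $Y_j$ be the image of $\Psi_j$, and let $(\tau_j,e_j)$ be the inverse of $\Psi_j$ on $Y_j$.
Locally, $\tau_j$ is $t$ plus a constant, and $\tau_{j+1}\equiv\tau_j\pmod{q^j}$ on $Y_{j+1}$.
By \eqref{eq:nest}, the closure of $Y_{j+1}$ is a compact subset of $Y_j$, and $\operatorname{vol}Y_{j+1}\le(\frac34)^m\operatorname{vol}Y_j$.
Hence
\[
\Sigma:=\bigcap_jY_j
\]
is compact and has measure zero.
Since $|y_\infty-y_j|<2\lambda^j$, the point $(\tau,y_\infty(\tau))$ lies in $\Sigma$, and there $\tau_j\equiv\tau$ for all $j$.

Choose a smooth function $\chi:D\to[0,1]$ with compact support that equals $1$ on $\{|e|\le\frac32\}$.
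Let $\chi_j:=\chi(e_j)$ on $Y_j$, extended by zero.
Then
\begin{equation}\label{eq:chi}
\chi_j=1\text{ on }Y_{j+1},\qquad\|\chi_j\|_{C^r}\le C\lambda^{-jr}\quad\text{for }0\le r\le k .
\end{equation}

Let $c_j$ be as in Section~\ref{sec:vdc}, with the present value of $q$.
On $Y_j\setminus\{t=0\}$ the residue $l_j:=\lfloor\tau_j\rfloor\in\Z/q^j\Z$ is locally constant.
With $\beta:=k+\frac12$ we define
\begin{align*}
V&:=\sum_{j\ge1}\chi_j\cdot(y_j-y_{j-1})'(\tau_j),\\
P&:=\sum_{j\ge1}\lambda^{\beta j}(1-\chi_j),\\
\tilde c&:=1+\sum_{j\ge1}\chi_j\cdot\bigl(c_j(l_j)-c_{j-1}(l_j)\bigr).
\end{align*}
By \eqref{eq:chi}, the $C^k$ norms of the $j$-th terms are, up to a constant, at most $\lambda^jq^{-j}\lambda^{-jk}$, $\lambda^{j/2}$ and $q^{-j}\lambda^{-jk}$, respectively.
These bounds are summable by \eqref{eq:q}, so the three functions are bounded and of class $C^k$.

On $\Sigma$ all the $\chi_j$ equal $1$.
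Therefore $P=0$ on $\Sigma$, and along $(\tau,y_\infty(\tau))$ we have $V=y_\infty'(\tau)$ and $\tilde c=c(\lfloor\tau\rfloor)$.

The complement of $\Sigma$ is the union of the shells $E_0:=Y\setminus Y_1$ and $E_j:=Y_j\setminus Y_{j+1}$, $j\ge1$.
Near a point of $E_j$, the function $\chi_i$ is identically $1$ if $1\le i<j$ and identically $0$ if $i>j$.
It follows that
\begin{equation}\label{eq:P}
P\ge\lambda^{\beta(j+1)}\quad\text{on }E_j .
\end{equation}
It also follows that $\tilde c=1$ on $E_0$, and that $\tilde c$ is a convex combination of $c_{j-1}(l_j)$ and $c_j(l_j)$ on $E_j$ for $j\ge1$.
So $\tilde c$ takes values in $[0,1]$.

Finally, on $Y_j$ we have $|V-y_j'(\tau_j)|\le C\lambda^jq^{-j}$.
Since $Z_0e_j=\lambda^{-j}(V-y_j'(\tau_j))$, we obtain
\begin{equation}\label{eq:Zchi}
|Z_0\chi_j|\le C .
\end{equation}

\subsection{Proof of \eqref{eq:clock}}
By scaling we may assume $A=1$.
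Let $D_j$ be the sequences given by Lemma~\ref{lem:vdc}, and set
\[
\varphi_j(\tau):=-\int_0^\tau\rho(s)\,D_j(\lfloor s\rfloor)\,\dd s,\qquad
\varphi:=\sum_{j\ge1}\chi_j\cdot\varphi_j(\tau_j).
\]
Each $\varphi_j$ is smooth and has period $q^j$, because $D_j$ has mean zero.
By \eqref{eq:vdc1},
\[
|\varphi_j|+|\varphi_j'|\le Cjq^{-j}.
\]
The $j$-th term of $\varphi$ thus has $C^1$ norm at most $Cjq^{-j}\lambda^{-j}$, and $\|\varphi\|_{C^1}\le C$.

On $E_0$ the function $\varphi$ and its differential vanish, while $|F(\tilde c)-\bar F|\le1$.
So there \eqref{eq:clock} follows from \eqref{eq:P}.

On $E_j$, with $j\ge1$, we have $\nabla_y\varphi=\varphi_j(\tau_j)\nabla_y\chi_j$.
Hence, by \eqref{eq:q},
\[
|\nabla_y\varphi|^2\le Cj^2q^{-2j}\lambda^{-2j}\le Cj^2\lambda^{(2k-1/4)j}\le C\lambda^{\beta j},
\]
where we used $2k-\frac14>\beta$.
Moreover, by \eqref{eq:Zchi} and \eqref{eq:vdc2},
\begin{align*}
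Z_0\varphi&=\sum_{i<j}\varphi_i'(\tau_j)+\chi_j\varphi_j'(\tau_j)+\varphi_j(\tau_j)Z_0\chi_j\\
&=-\rho(t)\bigl(F(c_{j-1}(l_j))-\bar F\bigr)+O(jq^{-j})\\
&=-\rho(t)\bigl(F(\tilde c)-\bar F\bigr)+O(jq^{-j}),
\end{align*}
and $jq^{-j}\le C\lambda^{\beta j}$ because $k+\frac78>\beta$.
Together with \eqref{eq:P}, this proves \eqref{eq:clock} outside $\Sigma$.
Both sides of the inequalities are continuous and $\Sigma$ has empty interior, so they hold everywhere.
The proof of Proposition~\ref{prop:clock} is complete.\qed

\section{Construction of the metric}\label{sec:metric}

Let $M$ and $|\cdot|$ be as in Theorem~\ref{TEO1}.
We apply Proposition~\ref{prop:model}, and Proposition~\ref{prop:clock} with $k:=n-4$, so that $m=n-3$.
We shall prove the following.

\begin{Prop}\label{prop:metric}
There are a metric $g_0$ of class $C^k$ on $M$ and a compact set $\Lambda$ of measure zero with the following property.
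Every $\xi\in H^1(M;\R)$ with $|\xi|=1$ is represented by a form $\Omega_\xi$ with $|\Omega_\xi|_{g_0}\le1$, and $\Lambda$ contains a $C^1$ curve $\sigma:[0,\infty)\to M$ of infinite length with $\Omega_\xi(\sigma')=|\sigma'|_{g_0}$.
\end{Prop}

\subsection{The metric on one handlebody}
Fix $\nu\in\cN$.
Lemma~\ref{lem:horse}, applied to the set $S_\nu$, provides a $3$-manifold $B$ with a map $t:B\to\R/\Z$ and a vector field $X$ such that $\dd t(X)=1$.
The set $\{\frac13\le t\le\frac23\}$ is a disjoint union of \emph{tubes} $B_\mu$, $\mu\in S_\nu$.
Every sequence of tubes is visited by a forward orbit of $X$ that stays in a fixed compact set $B_c$.

We consider the $n$-manifold
\[
W_\nu:=B\times D
\]
and its compact subset $\Lambda_\nu:=\{(b,y):b\in B_c,\ (t(b),y)\in\Sigma\}$, which has measure zero.
Functions on $Y$ are regarded as functions on $W_\nu$ through $(b,y)\mapsto(t(b),y)$.
We write $Z:=X+V$, so that $Z$ acts on such functions as $Z_0$.

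In the formulas below, $\mu$ denotes the index of the tube that contains the point.
It occurs only in terms with a factor $\rho(t)$, and these terms are extended by zero outside the tubes.

Let $C_1$ be a constant that dominates $CA$ and $CA^2$ in \eqref{eq:clock}.
Define
\[
a_0:=1+\rho(t)\bigl(L_\mu(\tilde c)-1\bigr),\qquad a:=a_0+(C_1+1)P,\qquad K:=C_1\sup a .
\]
The function $a$ is bounded and of class $C^k$, and $a\ge a_0\ge1$.
Let $h$ be a smooth non-negative quadratic form on $TB$ with kernel $\R X$.
We endow $W_\nu$ with the $C^k$ metric
\[
g_\nu:=a^2\,\dd t^2+K\,|\dd y-V\dd t|^2+h .
\]
The splitting $TW_\nu=\R Z\oplus(TB\cap\ker\dd t)\oplus\R^m$ is orthogonal for $g_\nu$, and $|Z|_{g_\nu}=a$.

Let $|\xi|=1$, and suppose first that $\pair\xi{w(\nu)}\ge0$.
Let $\varphi_{\nu,\xi}$ be the function that Proposition~\ref{prop:clock} associates with $F=H_{\nu,\xi}$, and set
\begin{equation}\label{eq:omega}
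\omega_{\nu,\xi}:=\pair\xi{w(\mu)}\,\rho(t)\,\dd t+(1-\rho(t))\,\dd t+\dd\varphi_{\nu,\xi}.
\end{equation}
If $\pair\xi{w(\nu)}<0$, we set $\omega_{\nu,\xi}:=-\omega_{\nu,-\xi}$.

\begin{Lem}\label{lem:local}
We have $|\omega_{\nu,\xi}|_{g_\nu}\le1$ on $W_\nu$.
If $\nu$ is as in Proposition~\ref{prop:model}\ref{mod:c}, then $\Lambda_\nu$ contains a forward orbit of $Z$ along which $\omega_{\nu,\xi}(Z)=a$.
\end{Lem}
\begin{proof}
We may assume $\pair\xi{w(\nu)}\ge0$, and we drop the indices $\nu,\xi$ from $\omega$, $\varphi$ and $H$.
By \eqref{eq:clock},
\begin{equation}\label{eq:omegaZ}
\omega(Z)=1+\rho(t)\bigl(\pair\xi{w(\mu)}-H(\tilde c)+\bar H-1\bigr)+R,\qquad|R|\le C_1P .
\end{equation}
The definition of $H$ and items \ref{mod:a} and \ref{mod:b} of Proposition~\ref{prop:model} give
\[
2-L_\mu(\tilde c)\le\pair\xi{w(\mu)}-H(\tilde c)+\bar H\le L_\mu(\tilde c).
\]
Therefore $2-a_0-C_1P\le\omega(Z)\le a_0+C_1P$, and in particular $|\omega(Z)|\le a-P$.
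The form $\omega$ vanishes on $TB\cap\ker\dd t$, and on $\R^m$ it equals $\nabla_y\varphi$.
We conclude that
\[
|\omega|_{g_\nu}^2=\frac{\omega(Z)^2}{a^2}+\frac{|\nabla_y\varphi|^2}K
\le\frac{|\omega(Z)|}a+\frac{C_1P}K\le1-\frac Pa+\frac P{\sup a}\le1 .
\]

Now suppose that $\bar H=0$.
For each integer $l\ge0$, let $\mu_l\in S_\nu$ realize the maximum in the definition of $H$ at the value taken by $\tilde c$ along $(\tau,y_\infty(\tau))$ for $\tau\in(l,l+1)$.
Let $b(\tau)$, $\tau\ge0$, be an orbit of $X$ in $B_c$ with $t(b(0))=0$ that visits the tubes $B_{\mu_0},B_{\mu_1},\dots$ in this order.
Then $(b(\tau),y_\infty(\tau))$ is an orbit of $Z$ in $\Lambda_\nu$.
Along it $P=0$, so \eqref{eq:omegaZ} reads $\omega(Z)=a_0=a$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:metric}}
By Lemma~\ref{lem:horse}, we can identify the manifolds $W_\nu$ with pairwise disjoint open subsets of $M$, in such a way that a loop of $W_\nu$ that crosses the tube $B_\mu$ once, and no other tube, has class $w(\mu)$.
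Set $\Lambda:=\bigcup_\nu\Lambda_\nu$.

Choose smooth closed forms $\alpha_\xi$ in the classes $\xi\in H^1(M;\R)$, depending linearly on $\xi$.
The first term of \eqref{eq:omega} is a smooth closed form, linear in $\xi$, with the same periods on $W_\nu$ as $\alpha_\xi$.
The second term is exact, because $\int\rho=1$.
Hence
\[
\omega_{\nu,\xi}=\alpha_\xi+\dd u_{\nu,\xi}\quad\text{on }W_\nu ,
\]
where the functions $u_{\nu,\xi}$, $|\xi|=1$, can be chosen uniformly bounded in $C^1$ on each compact subset of $W_\nu$.

Let $\kappa_\nu,\theta_\nu:M\to[0,1]$ be smooth functions with compact support in $W_\nu$, such that $\theta_\nu=1$ near $\Lambda_\nu$ and $\kappa_\nu=1$ near the support of $\theta_\nu$.
The forms
\[
\Omega_\xi:=\alpha_\xi+\sum_\nu\dd(\kappa_\nu u_{\nu,\xi}),\qquad|\xi|=1,
\]
represent $\xi$ and are uniformly bounded on $M$.
So there is a smooth metric $g_1$ with $|\Omega_\xi|_{g_1}\le1$ for all of them.
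Define
\[
g_0:=\sum_\nu\theta_\nu g_\nu+\Bigl(1-\sum_\nu\theta_\nu\Bigr)g_1 .
\]
On the support of $\theta_\nu$ we have $\Omega_\xi=\omega_{\nu,\xi}$.
There, the inequality of quadratic forms $\Omega_\xi^2\le g_\nu$ holds by Lemma~\ref{lem:local}, while $\Omega_\xi^2\le g_1$ holds everywhere.
Hence $\Omega_\xi^2\le g_0$.

The curve $\sigma$ is the orbit given by Lemma~\ref{lem:local}.
It lies in $\Lambda_\nu$, where $g_0=g_\nu$, and its speed is $a\ge1$.\qed

\medskip
We can now prove the results on stable norms.

\begin{proof}[Proof of Theorem~\ref{TEO1}]
Let $g\ge g_0$ be a continuous metric that agrees with $g_0$ on $\Lambda$.
The conclusions of Proposition~\ref{prop:metric} remain true with $g$ in place of $g_0$.
By Lemma~\ref{lem:calib}, $\|\xi\|_g=1$ whenever $|\xi|=1$.
So the stable norm of $g$ and $|\cdot|$ have the same dual norm, and they coincide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{TEO2}]
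Let $M$ be $\T^n$ or $\Gamma\backslash G$.
The stable norm of the given homogeneous metric is the quotient norm on the abelianization, and so it is Euclidean.
Let $g_0$ and $\Lambda$ be given by Theorem~\ref{TEO1} for this norm.

Take a coordinate ball disjoint from $\Lambda$, and identify it with a ball in the unit sphere $S^n$ that contains a closed hemisphere in its interior.
Let $g_S$ be the spherical metric, and let $\theta$ be a cut-off function with compact support in the ball that equals $1$ near the hemisphere.
For large $r$, the metric
\[
g:=(1-\theta)g_0+\theta r^2g_S
\]
satisfies $g\ge g_0$, so it has the same stable norm.
It contains a neighborhood of a round hemisphere of radius $r$.
Hence it has conjugate points, and its volume tends to infinity with $r$.

On the torus, each of the two lifted distances has bounded difference with the common stable norm, by Burago's theorem \cite{Bur92}.
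On $G$, two $\Gamma$-invariant geodesic distances with the same stable norm have ratio tending to $1$ at infinity, by Pansu's theorem \cite{Pan83,Bre14}.
\end{proof}

\section{Uniform graphs at bounded distance from $\R^n$}\label{sec:graph}

We first approximate the Euclidean distance in a narrow cone of directions.
Let $c(l)$ be the sequence of Section~\ref{sec:vdc} with $q=2$.
Throughout the section $T:=8$.

\begin{Prop}\label{prop:cone}
There are a metric graph $\mathcal G$ with bounded degrees and edge lengths between two positive constants, a map $p$ from its vertices to $\R^n$, a set of vertices that $p$ maps bijectively onto $T\Z^n$ (the \emph{junctions}), and a constant $C$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{cone:a} The number of vertices mapped into a unit ball is at most $C$.
\item\label{cone:b} For every unit vector $\xi$ there is a function $U$ on the vertices with $|U-\pair\xi p|\le C$, whose variation along each edge is at most the length of the edge.
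\item\label{cone:c} Let $x,x'$ be junctions such that $\Delta:=p(x')-p(x)$ is long enough and makes a small enough angle with $(1,\dots,1)$.
Then $x$ and $x'$ are joined by a path of length at most $|\Delta|+C$.
\end{enumerate}
\end{Prop}
\begin{proof}
Set
\[
\mathcal A(\tau):=\frac{T^2}{2\tau},\qquad e(c):=-\mathcal A'(T+c).
\]
We start from a directed graph over the line.
It has a junction at each position $Tl$, $l\in\Z$.
The junctions $Tl$ and $T(l+1)$ are joined by two directed paths with evenly spaced vertices.
The \emph{fast} path has $T$ edges and total \emph{action} $\mathcal A(T)$.
The \emph{slow} path has $T+1$ edges and total action $\mathcal A(T)-e(c(l))>0$.
On each path the action is divided equally among the edges.

For $E\ge0$, add $E$ to the action of every edge.
Then the cheaper of the two paths costs $F_E(c(l))$, where
\[
F_E(c):=\mathcal A(T)+ET+\min\{0,E-e(c)\}.
\]
The function $F_E$ is concave and $1$-Lipschitz on $[0,1]$.
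Since $\mathcal A'$ is increasing,
\begin{equation}\label{eq:FE}
\bar F_E=\min_{\tau\in[T,T+1]}\bigl(\mathcal A(\tau)+E\tau\bigr)\ge T\sqrt{2E}.
\end{equation}
By Lemma~\ref{lem:vdc}, applied to $-F_E$, for all $E$ and all finite intervals $I$
\begin{equation}\label{eq:sumFE}
\Bigl|\sum_{l\in I}\bigl(F_E(c(l))-\bar F_E\bigr)\Bigr|\le C .
\end{equation}

Fix $s\in(\frac T{T+1},1)$ and put $v:=s\sqrt n$.
The vertices of $\mathcal G$ are the $n$-tuples of vertices of the graph above, and $p$ records their positions.
Its junctions are the $n$-tuples of junctions.
An edge of $\mathcal G$ is an $n$-tuple of directed edges, so that all coordinates advance together.
Its length is
\[
\frac1v\Bigl(\frac{v^2}2+\text{the sum of the $n$ actions}\Bigr).
\]
Edges of $\mathcal G$ may be crossed in either direction.
The bounds on degrees and lengths and item \ref{cone:a} are clear.

\ref{cone:b}
Changing the signs of $\xi$ and $U$ if necessary, we assume $\sum_i\xi_i\ge0$.
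Let $\eta:=v\xi$ and $E_i:=\eta_i^2/2$, so that $\sum_iE_i=v^2/2$.
Define $u_i$ on the junctions of the line by $u_i(0)=0$ and
\[
u_i(T(l+1))-u_i(Tl)=T\eta_i+F_{E_i}(c(l))-\bar F_{E_i},
\]
and interpolate linearly along the fast and slow paths.
Set $U(x):=v^{-1}\sum_iu_i(x_i)$.
By \eqref{eq:sumFE}, $U-\pair\xi p$ is bounded independently of $\xi$.

By \eqref{eq:FE}, the increment above is at most $F_{E_i}(c(l))$.
So along each directed edge $u_i$ increases by at most the action plus $E_i$.
Summing over $i$, the increment of $U$ along an edge of $\mathcal G$ is at most its length.

On the other hand, $|F_{E_i}-\bar F_{E_i}|\le1$, so each increment of $u_i$ along an edge is at least $\eta_i-(|\eta_i|+1)/T$.
Since $\sum_i\eta_i\ge0$ and $\sum_i|\eta_i|\le n$, the increment of $vU$ is at least $-2n/T\ge-v^2/2$.
Hence the increment of $U$ is also at least minus the length of the edge.

\ref{cone:c}
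Write $\Delta_i=TN_i$ and let $\tau:=\lceil|\Delta|/v\rceil$.
Under our assumptions $\Delta_i/\tau$ is close to $s$, so that
\[
m_i:=\tau-TN_i\in\{0,\dots,N_i\}.
\]
In the $i$-th coordinate there are $N_i$ intervals to cross.
We take the slow path on $m_i$ intervals where $e(c(l))$ is largest, and the fast path on the others.
This uses exactly $\tau$ edges.
Choose $E\ge0$ that is at most $e(c(l))$ on the slow intervals and at least $e(c(l))$ on the fast ones.
By \eqref{eq:sumFE} and \eqref{eq:FE}, the total action $\mathcal A_i$ of our path satisfies
\[
\mathcal A_i+E\tau=\sum_lF_E(c(l))\le N_i\bar F_E+C\le N_i\,\mathcal A(\tau/N_i)+E\tau+C .
\]
That is, $\mathcal A_i\le\Delta_i^2/(2\tau)+C$.
The $n$ paths have the same number of edges, so they form a path in $\mathcal G$.
Its length is at most
\[
\frac{v\tau}2+\frac{|\Delta|^2}{2v\tau}+\frac{nC}v\le|\Delta|+\frac v2+\frac{nC}v .\qedhere
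\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TEO3}]
Take an open cone around $(1,\dots,1)$ of half the aperture allowed in \ref{cone:c}.
Finitely many images of it under orthogonal maps cover $\R^n\setminus\{0\}$.
Consider the disjoint union of the corresponding copies of $\mathcal G$, each mapped to $\R^n$ by $p$ followed by its orthogonal map.
We call the resulting map $p$ again.
Let $r:=T\sqrt n$.
Add an edge of length $r+2C$ between any two distinct vertices whose images are at distance at most $r$.
By \ref{cone:a}, the resulting graph is uniform.

Given a unit vector $\xi$, apply \ref{cone:b} on each copy.
We obtain a function $U$ with $|U-\pair\xi p|\le C$ that is $1$-Lipschitz along the old edges, and also along the new ones by the choice of their length.
Therefore
\[
d(x,x')\ge|p(x)-p(x')|-2C .
\]

Conversely, each vertex is within one new edge of a junction of each copy.
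If $p(x')-p(x)$ is long, choose a copy whose cone contains it, pass from $x$ and $x'$ to nearby junctions of that copy, and apply \ref{cone:c}.
This gives $d(x,x')\le|p(x)-p(x')|+C'$ for a constant $C'$.
If $p(x')-p(x)$ is bounded, then $x$ and $x'$ are joined by a bounded number of new edges through junctions.
\end{proof}

\subsubsection*{Concluding remarks}

\noindent(i)
In dimension two, a stable norm that is differentiable away from the origin forces minimal geodesics to fill the torus.
In Theorem~\ref{TEO1} the norm is real-analytic away from the origin, and yet it is entirely produced by geodesics in a set of measure zero.

\smallskip\noindent(ii)
A Euclidean stable norm bounds the volume of a torus from below, with equality only in the flat case \cite{BI95}.
Corollary~\ref{TEO2} shows that it gives no bound from above.

\smallskip\noindent(iii)
The loss of smoothness has one source.
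The $j$-th level of the solenoid changes the prices by about $q^{-j}$ on tubes of width $\lambda^j$, and comparison of volumes forces $q<\lambda^{-m}$.
So our construction cannot give metrics of class $C^\infty$ in any fixed dimension.

\smallskip\noindent(iv)
The graphs of Theorem~\ref{TEO3}, like the planar ones of \cite{BI15}, have infinitely many different edge lengths.
We do not know whether all edges can be taken of length one.

\appendix
\section{A braid and a horseshoe}\label{sec:app}

\begin{Lem}\label{lem:braid}
Let $m\ge2$.
For all small $\lambda>0$ there are an integer $q\ge\lambda^{-m+1/8}$ and a smooth $q$-periodic curve $\gamma:\R\to\R^m$ with $|\gamma|\le1$ that satisfies \eqref{eq:sep}.
\end{Lem}
\begin{proof}
Let $q:=\lceil\lambda^{-m+1/8}\rceil$.
For small $\lambda$, the ball of radius $\frac12$ contains $q+1$ distinct points $z_0,\dots,z_{q-1},z_*$ of the grid $20\lambda\Z^m$.
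The closed balls of radius $5\lambda$ around them are disjoint and lie in the open unit ball.
Since $m\ge2$, the unit ball remains connected when some of them are removed.

Place a token at each of $z_0,\dots,z_{q-1}$ and move the tokens one at a time: from $z_{q-1}$ to $z_*$, then from $z_{q-2}$ to $z_{q-1}$, and so on, then from $z_0$ to $z_1$, and finally from $z_*$ to $z_0$.
Each move can be made inside the unit ball, at distance at least $5\lambda$ from the other tokens.
We get smooth paths $p_l:[0,1]\to\R^m$ from $z_l$ to $z_{l+1}$, for $l\in\Z/q\Z$, that are constant near their endpoints and stay $5\lambda$ apart.
Set $\gamma(l+t):=p_l(t)$.
\end{proof}

\begin{Lem}\label{lem:horse}
For every finite non-empty set $S$ there are a connected $3$-manifold $B$, a smooth map $t:B\to\R/\Z$, a smooth vector field $X$ with $\dd t(X)=1$, and a compact set $B_c\subset B$, such that:
\begin{enumerate}[label=(\alph*)]
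\item the set $\{\frac13\le t\le\frac23\}$ has components $B_\mu$, $\mu\in S$, and $H_1(B;\Z)$ is freely generated by loops $\ell_\mu$, where $\ell_\mu$ crosses $B_\mu$ once in the direction of $X$ and crosses no other component;
\item for every sequence $(\mu_l)_{l\ge0}$ in $S$ there is an orbit $b:[0,\infty)\to B_c$ of $X$ with $t(b(0))=0$ and $b(l+\frac12)\in B_{\mu_l}$ for all $l$;
\item if $M$ is a connected manifold of dimension $n\ge4$, $D$ is an open $(n-3)$-ball, and classes $w(\mu)\in2H_\Z$ are given, then $B\times D$ embeds in $M$ so that $\ell_\mu$ has class $w(\mu)$.
Any finite number of such embeddings can be chosen with disjoint images.
\end{enumerate}
\end{Lem}
\begin{proof}
We suspend a baker's map.
Choose increasing affine contractions $s_\mu$ of $[0,1]$ whose images are disjoint and contained in $(0,1)$, and let $Q:=(0,1)^2$.
Take the block $(-\frac13,\frac13)\times Q$ and, for each $\mu$, a tube $B_\mu:=[\frac13,\frac23]\times Q$.
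Attach the end $t=\frac13$ of the tube to the face $t=\frac13$ of the block by $(z_1,z_2)\mapsto(s_\mu(z_1),z_2)$.
Attach the end $t=\frac23$ to the face $t=-\frac13$ by $(z_1,z_2)\mapsto(z_1,s_\mu(z_2))$.
The result $B$ is the interior of an orientable handlebody with one handle for each $\mu$.
The first coordinate defines $t$, we set $X:=\partial_t$, and (a) holds.

Let $\mathcal K\subset(0,1)$ be the non-empty compact set with $\mathcal K=\bigcup_\mu s_\mu(\mathcal K)$.
Let $B_c$ consist of the points of the block and of the tubes whose coordinates $(z_1,z_2)$ lie in $\mathcal K\times\mathcal K$.
This set is compact.
An orbit that crosses $B_\mu$ returns to $\{t=0\}$ by the map $(s_\mu(z_1),z_2)\mapsto(z_1,s_\mu(z_2))$.
So (b) holds for the orbit that starts at $z_1=\lim_{l}s_{\mu_0}\circ\dots\circ s_{\mu_l}(0)$ and at any $z_2\in\mathcal K$.

A class in $2H_\Z$ is represented by the square of a loop, hence by an orientation-preserving loop.
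By general position, we can realize the classes $w(\mu)$ by an embedded bouquet of such loops, and make finitely many bouquets disjoint.
A regular neighborhood of the bouquet is an orientable $n$-dimensional handlebody with one $1$-handle for each $\mu$.
The manifold $B\times D$ is the interior of a handlebody of the same type.
Two such handlebodies are diffeomorphic by a map that matches the handles, and (c) follows.
\end{proof}

\end{document}
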